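\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sI}{\mathcal I}
\newcommand{\sO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pet}{\pi_1^{\mathrm{\acute et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dt}{det}

\begin{document}

\title[Simply connected schemes over complete local rings]{Simply connected schemes over complete local rings in characteristic $p>0$}
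\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F35, 14G17, 14B20, 13A35}
\keywords{Stratified bundles, $F$-divided bundles, fundamental groups}

\begin{abstract}
We show that the \'etale fundamental group detects every non-trivial $F$-divided bundle on a scheme which has a compactification, with boundary of codimension $\ge2$, over a complete local ring of characteristic $p$ with algebraically closed residue field. The singularities are arbitrary, and the result holds for morphisms as well. This contains the theorem of Esnault and Srinivas, over every algebraically closed field. We remove the condition on the boundary for quasi-affine schemes and, over $\bar\F_p$, for bundles with bounded poles.
\end{abstract}
\maketitle

\section{Introduction}

The topological fundamental group of a complex variety is finitely generated, so by Mal\v cev and Grothendieck (\cite{Mal40}, \cite{Gro70}) its linear representations are governed by its finite quotients. Thus, if a morphism of complex varieties is trivial on \'etale fundamental groups, it pulls back every local system to a trivial one. The singularities play no role, and the same holds for the complement of an analytic subset in a germ.

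\medskip

In characteristic $p>0$, local systems are replaced by \emph{$F$-divided bundles}. These are sequences $\sE=(E_n)_{n\ge0}$ of vector bundles with isomorphisms $F^*E_{n+1}\cong E_n$, where $F$ is the absolute Frobenius. On a smooth variety they are the stratified bundles, that is, the $\sO$-coherent $\mathcal D$-modules \cite[Thm.~1.3]{Gie75}. Gieseker conjectured that they are all trivial on a smooth projective simply connected variety. Esnault and Mehta proved this \cite{EM10}, and Langer and Zhang extended it to normal proper varieties \cite{LZ25}. Versions for morphisms of projective varieties are proved in \cite{ES19}, \cite{Sun19}, \cite{SZ25} and \cite{Lan25}.

\medskip

Esnault asked what happens for non-proper varieties \cite[Questions~3.1]{Esn12}. Kindler settled the rank one case \cite{Kin11}. In any rank, Esnault and Srinivas \cite[Thm.~3.2]{ES16} gave a positive answer for the regular locus of a normal projective variety over $\bar\F_p$.

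\medskip

In this article we extend their theorem. Let $k$ be any algebraically closed field of characteristic $p$. A \emph{base ring} is a complete noetherian local $k$-algebra $R$ with residue field $k$; the case $R=k$ is allowed. For a scheme $U$ of finite type over $R$, consider the condition
\begin{itemize}
\item[(F)] $H^0(U_{\rm red},\mathcal G)$ is a finite $R$-module for every torsion-free coherent sheaf $\mathcal G$ on $U_{\rm red}$.
\end{itemize}
It holds if $U$ is open in a proper $R$-scheme, with complement of codimension $\ge2$ in each irreducible component.

\medskip

Our main result, Theorem~\ref{thm:main}, concerns a morphism $f:V\to U$ of connected schemes satisfying (F). It says that \emph{if an $F$-divided bundle of rank $r$ on $U$ is non-trivial on $V$, then some representation of $\pet(U)$ of rank $r$ over a finite field is non-trivial on $\pet(V)$.} For $f=\id$, it follows that $U$ has no non-trivial $F$-divided bundles if $\pet(U)=1$. So in the theorem of Esnault and Srinivas one may replace
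\begin{itemize}
\item[i)] $\bar\F_p$ by any algebraically closed field of characteristic $p$, and indeed by any base ring;
\item[ii)] the normal projective variety by any proper scheme;
\item[iii)] the regular locus by any connected open subscheme with boundary of codimension $\ge 2$, whatever its singularities.
\end{itemize}

\medskip

In Section~\ref{sec:noboundary} we drop (F) in two situations. The first is that of quasi-affine schemes, for instance arbitrary open subschemes of $\Spec R$ (Theorem~\ref{thm:local}). The second is that of arbitrary varieties over $\bar\F_p$. Such a variety is simply connected if and only if its \emph{tempered} $F$-divided bundles are trivial (Theorem~\ref{thm:second}). Temperedness is a bound on poles, tested on a dense affine open subset, and it is automatic under (F).

\medskip

As in \cite{EM10} and \cite{ES16}, we find a bundle fixed by a power of Frobenius by means of Hrushovski's theorem. Those articles apply it to a moduli space of stable sheaves, which is not available here. Instead, we show in Section~\ref{sec:bound} that the $E_n$ are described by bilinear forms with bounded denominators, which we call frames. This starts from an estimate for $p^{-1}$-linear maps of the kind used in \cite{And00} and \cite{Bli13}.

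\medskip

If $\dim R>0$, a frame still depends on infinitely many parameters in $k$. We use that Frobenius is a contraction for the adic topology. In Section~\ref{sec:main} this gives a limit of the $E_n$ which is periodic up to an automorphism of a large field. The limit is taken by ultraproducts, as in \cite{BDLD79}, after a recurrence argument familiar from the dynamical Mordell--Lang problem \cite{BGT15}. In Section~\ref{sec:spe} we specialize this limit to a periodic bundle over $k$. No specialization of fundamental groups is needed. We lift periodic points from a finite field, as in \cite{Fak03}, and this is possible because Frobenius has zero differential.

\section{Boundedness}\label{sec:bound}

Let $(R,\m)$ be a base ring, and put $\m^n=R$ for $n\le0$. Schemes of finite type over $R$ are excellent, and their Frobenius is finite. Passing to $U_{\rm red}$ changes neither $\pet(U)$ nor the $F$-divided bundles, since a power of $F$ factors through $U_{\rm red}$. So $U$ always denotes a \emph{reduced} scheme of finite type over $R$. We write $U_A$ for its base change to an $R$-algebra $A$. We fix the rank $r\ge1$. A section $x$ of $E_{n+j}$ induces a section $F^jx$ of $E_n$.

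For a coherent sheaf $\sF$ on $U$, set $\Gamma(\sF)=\Hom(\sF,\sO_U)$. Under (F) this is a finite $R$-module. If $A$ is flat over $R$, then $\Gamma(\sF)\otimes_RA=\Hom(\sF_A,\sO_{U_A})$.

\begin{defn}
A \emph{form} on $\sF$ over an $R$-algebra $A$ is an element $P=\sum\phi_i\otimes a_i$ of $\Gamma(\sF\otimes\sF)\otimes_RA$. The Leibniz formula for its minors $\dt(P(u_i,u'_j))_{i,j\le m}$ defines an element $\dt_mP\in\Gamma(\sF^{\otimes2m})\otimes_RA$. For $q=p^a$ we put $P^{[q]}=\sum F^{a*}\phi_i\otimes a_i^q$.

We call $P$ a \emph{frame} if $\dt_{r+1}P=0$ and the $r$-minors generate the unit ideal of $\sO_{U_A}$. A \emph{link} between forms $P$ on $\sF$ and $P'$ on $\sF'$ is a form $W$ on $\sF\oplus\sF'$ with diagonal blocks $P,P'$ and with $\dt_{r+1}W=0$.
\end{defn}

Let $P$ be a frame. By Cramer's rule, the quotient $G(P)$ of $\sF_A$ by the left kernel of $P$ is a vector bundle of rank $r$, and $P(u,u')=\xi(u')(x(u))$ for surjections $x:\sF_A\to G(P)$ and $\xi:\sF_A\to G(P)^\vee$. This property characterizes $G(P)$. So $G(P)$ commutes with pull-back, and $G(P^{[p]})=F^*G(P)$. If $A$ is flat, any such pair of surjections defines a frame. Consequently,
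\begin{equation}\label{link}
\text{linked frames have isomorphic bundles, and conversely if $A$ is flat.}
\end{equation}

Let $X=\Spec D$ be reduced and of finite type over $R$. A \emph{place} of $D$ is the pull-back of a non-archimedean absolute value by a homomorphism from $D$ to a field, such that $|R|\le1$. It is \emph{divisorial} if it comes from a discrete valuation on a component of $X$ whose valuation ring is essentially of finite type over $R$.

\begin{lem}\label{lem:places}
There are finitely many divisorial places $w$ such that $\|g\|=\max_w(1,|g|_w)$ has the following properties. Each set $\{g\in D:\|g\|\le C\}$, $C\ge1$, is a finite $R$-module. For each place there is a constant $C$ with $|g|\le\|g\|^C$ for all $g$.
\end{lem}
\begin{proof}
Let $\bar X$ be the normalization of a projective closure of $X$ over $R$, and let $H$ be the hyperplane at infinity. Take the places given by the components of $H$. A function with poles of order $\le m$ along them lies in the finite module $H^0(\bar X,\sO(mH))$. Any place extends to a valuation with a center on $\bar X$, so it is bounded on this module by $C^m$ for some $C$.
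\end{proof}

\begin{defn}
Let $\sE$ be $F$-divided on $X$. A family of subsets $N_n\subset E_n(X)$ is \emph{bounded} if, for every $\ell\in E_0^\vee(X)$ and every place, the numbers $|\ell(F^nx)|^{1/p^n}$, with $n\ge0$ and $x\in N_n$, are bounded.

We say that $\sE$ is \emph{tempered on $X$} if there are bounded families $N$ in $\sE$ and $N'$ in $\sE^\vee$ such that each $\id_{E_n}$ is a finite sum of tensors $x\otimes\xi$ with $x\in N_n$, $\xi\in N'_n$. An $F$-divided bundle on $U$ is \emph{tempered} if it is tempered on some dense affine open subset.
\end{defn}

For example, $\sE$ is tempered on $X$ if the $E_n$ are free and the gluing matrices and their inverses have entries in one finite $R$-module.

It suffices to test boundedness on generators $\ell$ and on the places of Lemma~\ref{lem:places}. Write $\id_{E_0}=\sum m_a\otimes\ell_a$ on $X$. We shall use the following rules.
\begin{itemize}
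\item[(B1)] Boundedness is preserved by pull-back along $D\to D'$. If $D\to D'$ is injective, it can be tested after pull-back, since divisorial places then extend to $D'$.
\item[(B2)] It is preserved by forming linear combinations, of any length, with coefficients in a fixed finite $R$-submodule of $D$. It is also preserved by passing to $(F^jN_{n+j})_n$.
\item[(B3)] The pairings $\xi(x)$ of two bounded families lie in a finite $R$-module, because $\xi(x)^{p^n}=\sum_a\ell_a(F^nx)\,(F^n\xi)(m_a)$.
\end{itemize}

The goal of this section is the following theorem.

\begin{thm}\label{thm:bound}
Let $\sE$ be an $F$-divided bundle of rank $r$ on $U$.
\begin{itemize}
\item[i)] If $U$ satisfies {\rm(F)}, then $\sE$ is tempered.
\item[ii)] If $\sE$ is tempered, there is a frame $\mathbf P=(P_n)_n$ over the ring $\prod_{n\in\N}R$ which is linked to $(P_{n+1}^{[p]})_n$ and satisfies $G(P_n)\cong E_n$ for all $n$.
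\end{itemize}
\end{thm}

We denote by $\nu:\tilde U\to U$ the normalization.

\begin{lem}\label{lem:regular}
Let $X=\Spec D$ be regular. Then $\sE$ is tempered on $X$ in each of the following cases:
\begin{itemize}
\item[a)] it is tempered on a dense affine open subset of $X$;
\item[b)] $X$ is dense and open in a scheme $U$ satisfying {\rm(F)}, and $\sE$ is defined on $U$.
\end{itemize}
\end{lem}
\begin{proof}
The Frobenius of $D$ is finite and faithfully flat. So there are $y_1,\dots,y_m\in D$ and $D$-linear maps $\psi_0,\dots,\psi_m:F_*D\to D$ with $\psi_0(1)=1$ and $g=\sum_{i\ge1}y_i\psi_i(g)^p$ for all $g$. They induce maps $E_n\to E_{n+1}$ by $\psi_i(g\,Fx)=\psi_i(g)x$. For a word $\alpha$ of length $n$ in $1,\dots,m$, put $\psi_\alpha=\psi_{\alpha_n}\cdots\psi_{\alpha_1}$ and $y_\alpha=\prod_j y_{\alpha_j}^{p^{j-1}}$. Then $m_a=\sum_\alpha y_\alpha F^n(\psi_\alpha m_a)$, and likewise for $\ell_a$. Applying $\psi_0^n$ to $\id_{E_0}$ gives
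\[
\id_{E_n}=\sum_{a,\alpha,\beta}\psi_0^n(y_\alpha y_\beta)\ \psi_\alpha m_a\otimes\psi_\beta\ell_a .
\]
The valuation ring of a divisorial place has finite Frobenius, so $|\psi_ig|\le C|g|^{1/p}$ for some $C\ge1$. Hence every composite $\psi$ of $n$ of the $\psi_i$ satisfies
\begin{equation}\label{gauge}
|\psi g|\le C^2|g|^{1/p^n}.
\end{equation}
By Lemma~\ref{lem:places}, the $\psi_0^n(y_\alpha y_\beta)$ lie in a finite $R$-module. By symmetry, it remains to show that the $\psi_\alpha m_a$ form a bounded family.

In case a), write $\id_{E_n}=\sum x\otimes\xi$ on the dense open subset. There $\psi_\alpha m_a=\sum\psi_\alpha\big((F^n\xi)(m_a)\big)\,x$. The coefficients lie in a finite module by \eqref{gauge}, and we apply (B2) and (B1).

In case b), consider the finitely many prime divisors of $\tilde U$ outside $X$. At each of them, \eqref{gauge} also holds for sections, with the norms given by the lattices $\nu^*E_n$. So the functions $(\psi_\beta\ell_b)(\psi_\alpha m_a)$ have poles of bounded order on $\tilde U$. By (F) they lie in a finite $R$-module. We conclude from
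\[
\ell_b(F^n\psi_\alpha m_a)=\sum_\beta y_\beta\big((\psi_\beta\ell_b)(\psi_\alpha m_a)\big)^{p^n}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:extend}
Let $\sE$ be defined on $U$, let $N$ be a bounded family on an affine open $X\subset U$, and let $\sI$ be the ideal of $U\setminus X$. There is an $e\ge1$ such that, for all $n$, every $x\in N_n$ extends to a homomorphism $\sI^e\to E_n$.
\end{lem}
\begin{proof}
View $x$ as a rational section, equal to zero on the components which miss $X$. It can have poles only along finitely many fixed prime divisors of $\tilde U$, and these give places of $\sO(X)$. The order of $x$ is $p^{-n}$ times that of $F^nx$, so it is bounded below. Thus $\sI^ex\subset E_n\otimes\nu_*\sO_{\tilde U}$ for a uniform $e$. Now increase $e$ by an exponent which kills the largest subsheaf of $\nu_*\sO_{\tilde U}/\sO_U$ supported outside $X$.
\end{proof}

\begin{lem}\label{lem:descent}
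Let $X'\to X$ be a dominant generically finite morphism of integral affine schemes of finite type over $R$. If the pull-back of $\sE$ is tempered on $X'$, then $\sE$ is tempered on a dense affine open subset of $X$.
\end{lem}
\begin{proof}
We may enlarge the extension of function fields and shrink $X$. So it suffices to treat a finite extension $D\subset D'$ which is either purely inseparable, or free, \'etale and Galois. If $D'^{\,p^j}\subset D$, the families $F^jN_{n+j}$ and $F^jN'_{n+j}$ are defined over $D$, and we are done. In the Galois case, let $b_1=1,b_2,\dots$ be a basis, with dual basis $b_i^*$ for the trace. Write $x=\sum b_ix_i$ and $\xi=\sum b_j\xi_j$. The $x_i=\sum_\gamma\gamma(b_i^*x)$, where $\gamma$ runs over the Galois group, form a bounded family, and so do the $\xi_j$. Take the coefficient of $b_1$ in $\id=\sum b_ib_j\,x_i\otimes\xi_j$.
\end{proof}

\begin{prop}\label{prop:singular}
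If $\sE$ is tempered on a dense affine open subset of $X=\Spec D$, then it is tempered on $X$.
\end{prop}
\begin{proof}
We use induction on $\dim X$. Choose a non-zero-divisor $t$ such that $D[1/t]$ is regular and $\sE$ is tempered on it. We may assume that $t$ is not a unit. By Lemma~\ref{lem:extend} and (B1), after replacing $t$ by a power, there are bounded families on $X$ with
\[
t\cdot\id_{E_n}=\sum_bx_b\otimes\xi_b .
\]
Let $\tilde D$ be the normalization. Choose $u\in\tilde D$, a non-zero-divisor on $\tilde D$ and on $\tilde D/t$, such that $D'=\tilde D[1/u]$ is regular. By Lemma~\ref{lem:regular}~a), $\sE$ is tempered on $D'$, hence on $\bar D'=(D'/t)_{\rm red}$. Each component of $\bar D=(D/t)_{\rm red}$ is dominated, generically finitely, by a component of $\bar D'$. By Lemma~\ref{lem:descent} and induction, there are bounded families on $\bar D$ with $\id=\sum\bar x\otimes\bar\xi$. We shall lift them to bounded families on $D$.

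By the Artin--Rees lemma, choose $m$ with $D\cap t^mD'=D\cap t^m\tilde D\subset t^2D$. Choose $j$ such that the $p^j$-th power of every element of $\sqrt{tD'}$ lies in $t^mD'$. Lift each $\bar x$ of level $n+j$ arbitrarily to $\hat x\in E_{n+j}(X)$.

Over $D'$, write $\id=\sum x'\otimes\xi'$ with bounded families, so that $\hat x=\sum\xi'(\hat x)x'$. By (B3), the images of the coefficients in $\bar D'$ lie in a finite $R$-module. Thus $\hat x$ agrees over $\bar D'$ with a member $x_1$ of a bounded family on $D'$. Then $F^j\hat x\equiv F^jx_1$ modulo $t^m$. By (B3) again, the functions $\xi_b(F^j\hat x)\in D$ lie in a finite $R$-module modulo $t^mD'$, hence also modulo $t^2D$.

So we can choose $g_b\equiv\xi_b(F^j\hat x)\bmod t^2D$ in a fixed finite $R$-submodule of $D$. Put $x^\flat=t^{-1}\sum g_bx_b$. Then $x^\flat\in F^j\hat x+tE_n(X)$, and the $x^\flat$ form a bounded family by (B1) and (B2). Define $\xi^\flat$ in the same way. Then $\epsilon=\sum x^\flat\otimes\xi^\flat$ is congruent to $\id_{E_n}$ modulo $t$, and
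\[
\id_{E_n}=\epsilon+\sum_b\frac{x_b-\epsilon(x_b)}{t}\otimes\xi_b .
\]
The fractions are sections on $X$, and they form a bounded family by (B1)--(B3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Part i) is Lemma~\ref{lem:regular}~b). For ii), let $X=\Spec D\subset U$ be a non-empty affine open. By Proposition~\ref{prop:singular} we have $\id_{E_n}=\sum_{b=1}^{M}x_b\otimes\xi_b$ on $X$ with bounded families. The number $M$ depends on $n$, and we first reduce it.

Let $\Lambda\ni1$ be a finite $R$-submodule of $D$ containing all the pairings, for all $n$. Let $S$ be the localization of the graded ring $R[\Lambda T]\subset D[T]$ at its homogeneous maximal ideal. The matrix $\Pi=(\xi_{b'}(x_b))$ is idempotent of rank $r$, so its principal $r$-minors add up to $1$. Hence the ideal $I\subset S$ of $r$-minors of $T\Pi$ contains $T^r$.

Over $S[1/T]$, the bilinear form $T\Pi$ factors through two quotient bundles of $\sO^M$ of rank $r$. Let $Y$ be the closure of the corresponding section in a product of two Grassmannians over $S$. On $Y$ the form factors through the two tautological quotients. The closed fibre of $Y$ has dimension $\le\dim S$. So $s=r+\dim S$ general vectors of $k^M$ generate both quotients on this fibre, hence on $Y$. They define $s$ sections of $E_n$ and $s$ sections of $E_n^\vee$, and an $s\times s$ matrix of pairings $\Pi'$. The ideal $J\subset S$ of $r$-minors of $T\Pi'$ satisfies $J\sO_Y=I\sO_Y$. Thus $T^r$ is integral over $J$.

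Huneke's uniform Brian\c con--Skoda theorem \cite[Thm.~4.13]{Hun92} gives, for a reduced noetherian ring with finite Frobenius, an integer $l$ such that the integral closure of $J^l$ lies in $J$ for every ideal $J$. So $T^{rl}\in J$, with $l$ independent of $n$. By homogeneity,
\begin{equation}\label{unit}
\text{$1$ is a combination of the $r$-minors of $\Pi'$ with coefficients in $\Lambda^{r(l-1)}$.}
\end{equation}

Do this for a finite affine cover $(X_i)$ of $U$, with a common $s$. Let $\sI_i$ be the ideal of $U\setminus X_i$. By Lemma~\ref{lem:extend}, the chosen sections give surjections from a fixed sheaf $\sF=\bigoplus_i(\sI_i^e)^{\oplus s}$ onto $E_n$ and onto $E_n^\vee$. They define frames $P_n$, and links $W_n$ between $P_{n+1}^{[p]}$ and $P_n$. Each block of $P_n$ or $W_n$ is determined by its restriction to a dense affine open subset of some $X_i\cap X_j$. There its entries are pairings of bounded families. So the $P_n$ and the $W_n$ lie in finite $R$-modules, and they define forms over $\prod R$. By \eqref{unit}, $(P_n)_n$ is a frame.
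\end{proof}

\section{First main theorem}\label{sec:main}

In this section and the next, $R\to R'$ is a $k$-algebra homomorphism of base rings, $U$ and $V$ are connected schemes of finite type over $R$ and $R'$ respectively, each satisfying (F), and $f:V\to U$ is an $R$-morphism.

\begin{thm}\label{thm:main}
Let $\sE$ be an $F$-divided bundle of rank $r$ on $U$ such that $f^*\sE$ is not trivial. Then for some $m\ge 1$ there is a continuous representation $\pet(U)\to GL_r(\F_{p^m})$ which is non-trivial on $\pet(V)$.
\end{thm}

\begin{cor}\label{cor:main}
Let $U$ be a connected scheme satisfying {\rm(F)}, for instance an open subscheme of a proper $R$-scheme whose complement has codimension $\ge2$ in each irreducible component.
\begin{itemize}
\item[i)] If $\pet(U)=1$, every $F$-divided bundle on $U$ is trivial.
\item[ii)] If $\pet(U)$ is finite, the category of $F$-divided bundles on $U$ is equivalent to that of finite dimensional $k$-linear representations of $\pet(U)$.
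\end{itemize}
\end{cor}
\begin{proof}
We first check (F) in the example. A torsion-free sheaf embeds into the direct image of a reflexive sheaf on $\tilde U$. By the dimension formula, $\tilde U$ has boundary of codimension $\ge2$ in the normalization of the proper scheme. So the direct image of the reflexive sheaf to this normalization is coherent, and (F) follows.

For i), take $f=\id$. For ii), apply i) to the universal cover $U'$, which also satisfies (F). The ring $\sO(U')$ is complete local with residue field $k$, so the unit object on $U'$ has endomorphism ring $\varprojlim_F\sO(U')=k$. We conclude by Galois descent.
\end{proof}

The next lemma is a variant of \cite[Prop.~1.7]{Gie75}. Instead of (F), it uses only that $\sO(U)$ is finite over $R$.

\begin{lem}\label{lem:free}
If $E_n$ is free for infinitely many $n$, then $\sE$ is trivial.
\end{lem}
\begin{proof}
All the $E_n$ are free, so $\sE$ is given by invertible matrices $g_n$ over the complete local ring $\sO(U)$. As $k$ is perfect, successive constant changes of bases make the $g_n$ congruent to $1$ modulo the maximal ideal. Then $b_n=g_ng_{n+1}^{[p]}g_{n+2}^{[p^2]}\cdots$ converges, and $b_n=g_nb_{n+1}^{[p]}$. So the $b_n$ trivialize $\sE$.
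\end{proof}

For a finite $R$-module $H$ and a $k$-algebra $B$, put
\[
H_B=\varprojlim_n\,(H/\m^nH)\otimes_kB=H\otimes_RR_B .
\]
The \emph{$n$-jet} of an element of $H_B$ is its image in $(H/\m^nH)\otimes_kB$. After a choice of $k$-basis, it is a finite tuple of elements of $B$. The letter $K$ will denote an algebraically closed extension of $k$. The ring $R_K$ is complete, noetherian, local and flat over $R$, and $\Aut(K/k)$ acts on it.

For frames $P,P'$ over $R_K$, let $d(P,P')$ be the supremum of the $n$ such that $P$ and $P'$ are linked over $R_K/\m^nR_K$. It has two basic properties.
\begin{itemize}
\item[(D1)] The inequality $d(P,P')\ge n$ is a constructible condition on the $n$-jets, defined over $k$. It holds if the two jets are equal.
\item[(D2)] We have $d(P,P')=\infty$ if and only if $G(P)\cong G(P')$.
\end{itemize}
Indeed, (D1) follows from Chevalley's theorem, and from the link with four equal blocks. For (D2) we use \eqref{link} and strong approximation \cite{PP75}: a finite system of polynomial equations over a complete noetherian local ring has a solution if it has one modulo every power of the maximal ideal.

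Let $\mathbf 1$ be the standard frame on $\sO^r$. Put $\delta(P)=d(f^*P,\mathbf 1)$, computed on $V$ over $R'_K$. Then $\delta(P)$ is finite if and only if $f^*G(P)$ is not free, and $\delta(P)\ge n$ is a constructible condition on the $n$-jet of $P$.

\medskip

A \emph{specialization} of a frame over an $R$-algebra $\mathcal T$ is its image under an $R$-algebra homomorphism $\mathcal T\to R_K$.

\begin{prop}\label{prop:contract}
Let $\mathbf P,\mathbf P'$ be frames over $\mathcal T$. There is an integer $C\ge0$, independent of $K$, with the following property. Let $P,Q$ be specializations of $\mathbf P$, and $P',Q'$ specializations of $\mathbf P'$, all over $R_K$. If $G(Q)\cong F^*G(P)$ and $G(Q')\cong F^*G(P')$, then
\[
d(Q,Q')\ge p\,d(P,P')-C .
\]
\end{prop}
\begin{proof}
Otherwise, for each $j\in\N$ there are such frames $P_j,Q_j,P'_j,Q'_j$ over some $R_{K_j}$, and an integer $n_j\le d(P_j,P'_j)$, with $d(Q_j,Q'_j)<pn_j-j$. Since they are specializations of fixed frames, they assemble into frames $P,Q,P',Q'$ over $A=\prod_jR_{K_j}$. As $R$ is noetherian, $A$ is flat over $R$. Put
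\[
\mathfrak a_c=\prod_j\m^{pn_j-c}R_{K_j},\qquad\mathfrak a=\bigcup_{c\ge0}\mathfrak a_c .
\]
By the Artin--Rees lemma, $JA\cap\mathfrak a=J\mathfrak a$ for every ideal $J\subset R$. Thus $A/\mathfrak a$ is flat over $R$.

Over $A$, the frame $Q$ is linked to $P^{[p]}$, and $Q'$ is linked to $P'^{[p]}$. Applying Frobenius to the links modulo $\m^{n_j}$ shows that $P^{[p]}$ and $P'^{[p]}$ are linked over $A/\mathfrak a$. By \eqref{link} and flatness, $Q$ and $Q'$ are linked over $A/\mathfrak a$. They are then linked over some $A/\mathfrak a_c$. So $d(Q_j,Q'_j)\ge pn_j-c$ for all $j$, a contradiction.
\end{proof}

In particular $d(Q,Q')-C\ge p\,(d(P,P')-C)$. So if $d>C$ at some stage, then $d\ge p^i$ after $i$ further Frobenius pull-backs.

\begin{lem}\label{lem:recur}
Let $(z_n)$ be a sequence in $k^m$. There are a non-principal ultrafilter on $\N$, an integer $a\ge1$, and infinitely many $i$ with the following property. If $K$ is the ultrapower of $k$, the classes in $K^m$ of $(z_{n+i})_n$ and $(z_{n+i+a})_n$ are conjugate under $\Aut(K/k)$.
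\end{lem}
\begin{proof}
Let $\mu$ be a translation invariant, finitely additive probability measure on the subsets of $\N$. If $\mu(S)>0$, the pigeonhole principle gives arbitrarily large $i$ with $\mu(S\cap(S-i))>0$. Let $Z\subset\A^m_k$ be a minimal closed subset with $\mu\{n:z_n\in Z\}>0$. It is irreducible.

Choose $a\ge 1$ such that $S_0=\{n:z_n,z_{n+a}\in Z\}$ has positive measure. Then choose $i_1<i_2<\cdots$ such that each $S_j=S_{j-1}\cap(S_{j-1}-i_j)$ has positive measure. Take an ultrafilter containing all the $S_j$ and the complements of all null sets. For $i=i_j$, both classes lie in $Z(K)$ and in no smaller closed subset defined over $k$. So both are generic points of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathbf P=(P_n)$ be given by Theorem~\ref{thm:bound}. Let $C$ be the constant of Proposition~\ref{prop:contract} for the pair $(\mathbf P,\mathbf P)$ on $U$. Let $C'$ be the constant for the pair $(f^*\mathbf P,\mathbf 1)$ on $V$. If $\delta(P_n)>C'$ for infinitely many $n$, then $\delta(P_n)=\infty$ for all $n$, and $f^*\sE$ is trivial by Lemma~\ref{lem:free}. So $\delta(P_n)\le C'$ for all large $n$.

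Apply Lemma~\ref{lem:recur} to the $(C+1)$-jets of the $P_n$. Taking classes of jets defines an $R$-algebra homomorphism $\prod R\to R_K$. Let $Q_i$ be the image of $(P_{n+i})_n$. It is a specialization of $\mathbf P$, and $G(Q_i)\cong F^*G(Q_{i+1})$. By (D1) and \L o\'s's theorem, $\delta(Q_i)\le C'$.

For infinitely many $i$, there is $\sigma_i\in\Aut(K/k)$ with $d(\sigma_iQ_{i+a},Q_i)>C$. By Proposition~\ref{prop:contract},
\[
d(\sigma_iQ_a,Q_0)\ge p^i .
\]
Replace $K$ by its ultrapower for a non-principal ultrafilter on the set of these $i$. The $\sigma_i$ define an automorphism $\sigma$ of the new field, and $d(\sigma Q_a,Q_0)=\infty$ by (D1). By (D2), the frame $P=Q_a$ satisfies
\[
G(\sigma P)\cong F^{a*}G(P),\qquad\delta(P)<\infty .
\]

Theorem~\ref{thm:spe} below now gives a vector bundle $E$ of rank $r$ on $U$, with an isomorphism $F^{m*}E\cong E$, such that $f^*E$ is not free. The fixed sections of $E$ in the \'etale topology form an $\F_{p^m}$-local system $\mathbb L$ of rank $r$, and $E=\mathbb L\otimes_{\F_{p^m}}\sO_U$ (this is Lang's theorem; see \cite[Satz~1.4]{LS77}). Hence $f^*\mathbb L$ is not constant.
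\end{proof}

\begin{rmk}
One cannot replace ``complete'' by ``strictly henselian''. Let $R_0$ be the henselization of $\bar\F_p[t]$ at the origin. For $\alpha=\sum\alpha_np^n\in\Z_p$, the units $(1+t)^{\alpha_n}$ define an $F$-divided line bundle on the simply connected scheme $\Spec R_0$. It is trivial only if $(1+t)^\alpha\in R_0$. As $R_0$ is countable, this fails for all but countably many $\alpha$.
\end{rmk}

\section{Specialization}\label{sec:spe}

This section supplies the last step of the proof of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:spe}
Let $\sigma\in\Aut(K/k)$ and $q=p^a>1$. Let $P$ be a frame over $R_K$ with $G(\sigma P)\cong G(P^{[q]})$ and $\delta(P)<\infty$. Then there are an integer $m\ge1$ and a vector bundle $E$ of rank $r$ on $U$ such that $F^{m*}E\cong E$ and $f^*E$ is not free.
\end{thm}

We use Hrushovski's theorem \cite[Cor.~1.2]{Hru04}, in the form proved by Varshavsky \cite[Thm.~0.1, Cor.~0.2]{Var18}. Let $c_1,c_2:Y\to Z$ be dominant morphisms of geometrically irreducible varieties over a finite field, with Frobenius $\phi$. Then the points $u\in Y(\bar\F_p)$ with $c_2(u)=\phi^nc_1(u)$ for some $n$ are dense. For such a point, the sequence $u_i=\phi^{ni}(u)$ is periodic and satisfies $c_2(u_i)=c_1(u_{i+1})$. We call a periodic sequence with this property a \emph{cycle}.

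\begin{lem}\label{lem:cycle}
Let $Z$ be an integral affine $k$-variety, $t$ the coordinates on $\A^b$, and $Y\subset Z\times\A^b$ a non-empty open subset. Let $\psi:Y\to Z$ be a dominant morphism whose coordinates lie in $k(Z)^p(t)$. Then there is a periodic sequence $(z_i,t_i)_{i\in\Z}$ in $Y(k)$ with $z_{i+1}=\psi(z_i,t_i)$.
\end{lem}
\begin{proof}
After shrinking $Z$ and $Y$, we may assume that $Z$ is smooth. Choose models over the spectrum $S$ of a finitely generated subring of $k$. We can arrange that $Z_S$ and $Y_S$ are smooth with geometrically integral fibres, that $\psi$ is dominant on all fibres, and that its derivative along $Z_S/S$ vanishes. Hrushovski's theorem gives a cycle, of some period $m$, over a closed point of $S$.

The cycles of period $m$ form the subscheme of the $m$-fold fibre product of $Y_S$ defined by $z_{i+1}=\psi(z_i,t_i)$, $i\in\Z/m$. As $\psi$ has zero derivative along $Z$, the Jacobian criterion shows that this subscheme is smooth over $S$. It is not empty, so its generic fibre is not empty.
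\end{proof}

Let $B\subset K$ be a $k$-subalgebra and $H,H'$ finite $R$-modules. An element of $H_K$ is \emph{$B$-rational modulo $\m^n$} if its $n$-jet has coordinates in $B$. For $n=\infty$ this means that it lies in $H_B$. This applies to linear maps $L:H_K\to H'_K$, viewed in $\Hom_R(H,H')_K$. We call $c\ge0$ an \emph{Artin--Rees constant} for $L$ if
\[
\im L\cap\m^nH'_K\subset L(\m^{n-c}H_K)\quad\text{for all }n .
\]

\begin{lem}\label{lem:div}
Let $B_0\subset K$ be a finitely generated $k$-algebra, and let $L$ be $B_0$-rational modulo $\m^{c+1}$. There is a non-zero $\beta\in B_0$ with the following property.

Let $B_0[1/\beta]\subset B\subset K$, and let $L'\equiv L\bmod\m^{c+1}$ have Artin--Rees constant $c$. Let $0\le n\le n'\le\infty$ and $y\in\im L'\cap\m^nH'_K$. If $L'$ and $y$ are $B$-rational modulo $\m^{n'}$, then $y\equiv L'u\bmod\m^{n'}$ for some $u\in\m^{n-c}H_B$.
\end{lem}
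\begin{proof}
For $n\ge0$, the $(c+1)$-jet of $L$ induces a map
\[
(\m^{n-c}H/\m^{n+1}H)\otimes_kB_0\to(\m^{n-c}H'/\m^{n+1}H')\otimes_kB_0 .
\]
Let $Q_n$ be its cokernel. Then $\bigoplus Q_n$ is a finite module over the finitely generated $B_0$-algebra $\bigoplus_{j\ge0}(\m^j/\m^{j+c+1})\otimes_kB_0$. By generic flatness, there is $\beta\ne0$ such that all $Q_n[1/\beta]$ are flat over $B_0[1/\beta]$. Then $Q_n\otimes_{B_0}B\to Q_n\otimes_{B_0}K$ is injective.

Suppose $n<n'$. The class of $y$ in $Q_n\otimes B$ vanishes over $K$, so it is zero. Hence $y-L'u\in\m^{n+1}H'_K$ for some $u\in\m^{n-c}H_B$. This difference satisfies the hypotheses with $n+1$ in place of $n$, and we iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spe}]
Let $G=G(P)$, and let $\sF_0$ be the sheaf which carries $P$. The $R_K$-modules $\Hom(\sF_0,G)$ and $\Hom(\sF_0,G^\vee)$ embed in $\Gamma(\sF_0\otimes\sF_0)_K$, so they are finite. Choose generators $x_1,\dots,x_s$ and $\xi_1,\dots,\xi_s$. We replace $P$ by the frame $(\xi_j(x_i))_{i,j}$ on $\sF=\sF_0^{\oplus s}$, which defines the same bundle. Choose a link
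\[
W=\begin{pmatrix}P^{[q]}&M\\M'&\sigma P\end{pmatrix},\qquad\text{and put } v=(M,M').
\]
We attach to $W$ four linear maps of the kind considered above.
\begin{itemize}
\item[1)] The $(r+1)$-minors with just one row, or just one column, outside the block $P^{[q]}$ are linear in $v$. Their vanishing reads $L_1v=0$, where $L_1$ is polynomial in $P^{[q]}$. We write $H_K$ for the source of $L_1$.
\item[2)] For $s\times s$ matrices $g,h$ over $R_K$, put $L_2(g,h)=(Mh,gM')$. By Cramer's rule, the kernel of $L_1$ is $\Hom(\sF,F^{a*}G^\vee)\oplus\Hom(\sF,F^{a*}G)$. The $\sigma\xi_j$ generate $\Hom(\sF_0,F^{a*}G^\vee)$ and the $\sigma x_i$ generate $\Hom(\sF_0,F^{a*}G)$. So $\ker L_1=\im L_2$.
\item[3)] The map $L_3(Q)=\dt_r(P^{[q]})\otimes Q$, defined on forms $Q$ on $\sF$, is injective. The vanishing of the minors with one row and one column outside $P^{[q]}$ reads $L_3(\sigma P)=\Theta(P^{[q]},v)$, with $\Theta$ polynomial.
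\item[4)] Let $(X_i)$ be a finite affine cover of $U$. Choose finite $R$-submodules $\Lambda_i\subset\sF^{\otimes2r}(X_i)$, of the form $\Lambda_{i,0}\otimes(R^s)^{\otimes2r}$, such that $\dt_rP$ takes the value $1$ on $(\Lambda_i)_K$. Choose finite submodules $\Lambda'_i\subset\sO(X_i)$ containing $1$ and all values of $\Gamma(\sF^{\otimes2r})$ on $\Lambda_i$. Evaluation of $\dt_rP$ gives $L_4:\bigoplus(\Lambda_i)_K\to\bigoplus(\Lambda'_i)_K$, and $(1,\dots,1)\in\im L_4$.
\end{itemize}
A \emph{change of generators} by $g,h\in GL_s(R_K)$ is the substitution
\[
P\mapsto gPh,\qquad M\mapsto g^{[q]}M\,\sigma(h),\qquad M'\mapsto\sigma(g)\,M'h^{[q]} .
\]
It preserves $\delta(P)$, and it changes each $L_i$ only by automorphisms of the source and the target. So there is an integer $c\ge\delta(P)$ which is an Artin--Rees constant for all four maps after any change of generators. By flatness, it remains one after enlarging $K$. Put $N=3c+1$.

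\begin{claim}\label{claim1}
After enlarging $(K,\sigma)$ and changing generators, the following holds. Let $z$ be the $N$-jet of $P$ and $y$ the $(N+c)$-jet of $v$. There is a subtuple $t$ of $y$ such that
\begin{itemize}
\item[i)] the coordinates of $y$ and of $\sigma z$ lie in $k(z^q,t)$;
\item[ii)] the coordinates of $t,\sigma t,\sigma^2t,\dots$ are algebraically independent over $k(z)$.
\end{itemize}
\end{claim}
\begin{proof}
For $i\in\Z$, let $g_i,h_i$ be matrices whose $(N+c)$-jets consist of new independent indeterminates. We lift them by a fixed $k$-linear section of $R\to R/\m^{N+c}$. Let $K_i$ be generated over $K$ by the indeterminates of index $\le i$. Extend $\sigma$ to an algebraic closure of $\bigcup K_i$ so that it raises the index by one. This is the new field $K$. Change generators by $g_0,h_0$. Then $z$ has coordinates in $K_0$.

Let $\mathcal K$ be the space of $(N+c)$-jets of elements of $\ker L_1$. By the choice of $c$, it is the image of the kernel of $L_1$ modulo $\m^{N+2c}$. The $qN$-jet of $P^{[q]}$ is linear in $z^q$, and $qN\ge N+2c$. So $\mathcal K$ is defined over $k(z^q)$. Choose among the jet coordinates a coordinate system on $\mathcal K$, and let $t$ be its value at $y$. Then $y$ has coordinates in $k(z^q,t)$.

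By 2), $y$ is the image of the jet of $(g_1,h_1)$ under a linear surjection onto $\mathcal K$ defined over $K_0$. So $t$ lies in $K_1$ and is algebraically independent over $K_0$. As $\sigma K_i=K_{i+1}$, this gives ii).

Finally, the linear system $L_3Q\equiv\Theta\bmod\m^{N+c}$ has coefficients in $k(z^q,t)$, so it has a solution over this field. Since $L_3$ is injective, every solution is congruent to $\sigma P$ modulo $\m^N$. This completes the proof of i).
\end{proof}

We keep these elements $z,t$ of $K$ from now on. Choose a non-zero $\beta_0\in k[z]$ which satisfies Lemma~\ref{lem:div} for $L_1,L_3,L_4$, with $B_0=k[z]$. By (D1), we may also require that the condition $\delta\le c$ holds at all points of $\Spec k[z,1/\beta_0]$. Let $\beta\in k[z,t]$ be a non-zero multiple of $\beta_0$ such that $y$ and $\sigma z$ have coordinates in $k[z,t,1/\beta]$. Put
\[
B=k[\sigma^iz,\ \sigma^it,\ \sigma^i\beta^{-1}:i\in\Z]\subset K .
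\]
Then $\sigma B=B$. In what follows, ``rational'' means $B$-rational.

\begin{claim}\label{claim2}
After a change of generators congruent to $1$ modulo $\m^{c+1}$, $P$ is a frame over $R_B$ and $W$ is a link over $R_B$.
\end{claim}
\begin{proof}
Suppose that $P$ is rational modulo $\m^n$ and that $v$ is rational modulo $\m^{n+c}$, for some $n\ge N$. This is true for $n=N$. We shall pass to $n+1$ by a change of generators congruent to $1$ modulo $\m^{n-c}$. As $n-c\ge c+1$, such changes preserve the $(c+1)$-jets of the $L_i$, so Lemma~\ref{lem:div} remains applicable.

Write $v=v_0+w$ with $v_0\in H_B$ and $w\in\m^{n+c}H_K$. Both $L_1$ and $L_1w=-L_1v_0$ are rational modulo $\m^{qn}$. By Lemma~\ref{lem:div}, there is $u\in\m^nH_B$ with $L_1(w-u)\equiv0\bmod\m^{qn}$. So $w-u$ is congruent modulo $\m^{qn-c}$ to some $\kappa\in\ker L_1$, and $\kappa\in\m^nH_K$. By 2), $\kappa=L_2(g',h')$ with $g',h'\equiv0\bmod\m^{n-c}$.

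Change generators by $g=\sigma^{-1}(1-g')$ and $h=\sigma^{-1}(1-h')$. Put $n'=q(n-c)$, so that $n+c+1\le n'\le qn-c$. Modulo $\m^{n'}$ we have $g^{[q]}\equiv h^{[q]}\equiv1$. Hence, modulo $\m^{n'}$, the form $P^{[q]}$ is unchanged and $v$ becomes $v-\kappa\equiv v_0+u$. So the new $v$, $L_3$ and $\Theta$ are rational modulo $\m^{n'}$. By Lemma~\ref{lem:div} and the injectivity of $L_3$, the new $\sigma P$ is rational modulo $\m^{n'-c}$. The same then holds for $P$, and the induction step is complete.

The product of these changes converges. In the limit, $P$ and $W$ are defined over $R_B$. Their $(r+1)$-minors vanish over $R_B$ because they vanish over $R_K$. Lemma~\ref{lem:div}, with $n'=\infty$, shows that $(1,\dots,1)$ lies in the image of $L_4$ over $R_B$. So $P$ is a frame over $R_B$.
\end{proof}

Let $Z=\Spec k[z]$ and $Y=\Spec k[z,t,1/\beta]\subset Z\times\A^b$. Let $\psi:Y\to Z$ be the dominant morphism induced by $\sigma$. For each $l\ge0$, consider the chains $(z_i,t_i)_{|i|\le l}$ in $Y$ with $z_{i+1}=\psi(z_i,t_i)$. They form a closed subscheme of $Y^{2l+1}$. The coordinates $z_{-l},t_{-l},\dots,t_l$ identify it with an open subscheme of $Z\times\A^{b(2l+1)}$. By Claim~\ref{claim1}~ii), the chain $(\sigma^iz,\sigma^it)_{|i|\le l}$ is its generic point. So $B$ is the union of the coordinate rings of these schemes of chains.

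By Claim~\ref{claim1}~i), Lemma~\ref{lem:cycle} applies to $\psi$. The periodic sequence it provides defines a $k$-algebra homomorphism $\chi:B\to k$ with $\chi\circ\sigma^m=\chi$ for some $m\ge1$. The forms $P_i=\chi(\sigma^iP)$ are frames over $R$, and $\chi(\sigma^iW)$ links $P_i^{[q]}$ to $P_{i+1}$. Since $P_m=P_0$, the bundle $E=G(P_0)$ satisfies $F^{am*}E\cong E$. The $(c+1)$-jet of $P_0$ is a truncation of $\chi(z)$, and $\chi(\beta_0)\ne0$. So $\delta(P_0)\le c$, and $f^*E$ is not free.
\end{proof}

\section{Some theorems without condition on the boundary}\label{sec:noboundary}

We no longer assume (F).

\subsection{Quasi-affine schemes}
For these schemes, finiteness of the fundamental group already implies (F).

\begin{thm}\label{thm:local}
Let $U$ be a connected quasi-affine scheme of finite type over a base ring $R$, for instance any connected locally closed subscheme of $\Spec R$. Then both assertions of Corollary~\ref{cor:main} hold for $U$.
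\end{thm}

This applies to the regular locus of every base ring which is a domain, whether or not the singularity is isolated.

\begin{lem}\label{lem:AS}
Let $U$ be reduced and of finite type over $R$. If $H^1_{\mathrm{\acute et}}(U,\Z/p)$ is finite, then $\sO(U)$ is a finite $R$-module.
\end{lem}
\begin{proof}
Let $w$ be a divisorial place of a dense affine open subset. Suppose that some $g\in\sO(U)$ has a pole at $w$, and choose $g$ with a pole of minimal order. For $\lambda\in k^\times$, we cannot have $\lambda g=h^p-h$ with $h\in\sO(U)$, since $h$ would have a pole of smaller order. So $k$ embeds into $H^1_{\mathrm{\acute et}}(U,\Z/p)$ by Artin--Schreier theory, a contradiction. Now apply Lemma~\ref{lem:places}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that $\pet(U)$ is finite, and let $\mathcal G$ be torsion-free and coherent. Its dual is globally generated, so $\mathcal G$ embeds into some $\sO_U^n$. By Lemma~\ref{lem:AS}, $U$ satisfies (F).
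\end{proof}

\subsection{Second main theorem}
Over the ground field of \cite{ES16}, we can treat all varieties if we restrict to tempered bundles.

\begin{thm}\label{thm:second}
Let $U$ be any reduced connected scheme of finite type over $R=k=\bar\F_p$. Then $\pet(U)=1$ if and only if every tempered $F$-divided bundle on $U$ is trivial.
\end{thm}
\begin{proof}
Let $h:U'\to U$ be a connected finite \'etale Galois cover of degree $>1$. The $F$-divided bundle $h_*\sO_{U'}$ becomes trivial on $U'$, so it is tempered by Lemma~\ref{lem:descent}. It is not trivial, since its space of horizontal sections is $\varprojlim_F\sO(U')=k$.

Conversely, suppose that $\pet(U)=1$ and that $\sE$ is tempered and non-trivial. By Lemmas~\ref{lem:AS} and~\ref{lem:free}, $E_n$ is not free for large $n$. The frames $P_n$ of Theorem~\ref{thm:bound} lie in a finite dimensional vector space. Apply Lemma~\ref{lem:recur} to them. We obtain $\sigma\in\Aut(K/k)$, $q=p^a$, and a frame $P$ over $K$, the class of a shift of $(P_n)_n$, with a link $W$ between $P^{[q]}$ and $\sigma P$. The bundle $G(P)$ is not free. Indeed, a link between $P$ and $\mathbf 1$ would give, by \L o\'s's theorem, a link between $P_n$ and $\mathbf 1$ for infinitely many $n$.

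Choose finitely generated $k$-algebras $A\subset A'\subset K$ such that $P$ is a frame over $A$, $\sigma A\subset A'$, and $W$ is defined over $A'$. The inclusion and $\sigma$ define dominant morphisms $c_1,c_2:\Spec A'\to\Spec A$. By Hrushovski's theorem, the points lying on cycles are dense. A cycle $(u_i)_{i\in\Z/m}$ gives bundles $G_i=G(P(c_1u_i))$, and the links $W(u_i)$ give isomorphisms $F^{a*}G_i\cong G_{i+1}$. As $\pet(U)=1$, the $G_i$ have bases compatible with these isomorphisms.

We bound the poles of these bases independently of the cycle. Let $(e_i)$ be a compatible system of basis vectors. Through the surjection $\sF\to G_i^\vee$, each $e_i$ defines an element $\phi_i\in\Gamma(\sF)$. Let $v_1,\dots,v_n$ generate $\sF$ on a dense affine open subset $X$. On $X_{A'}$, the image of each $F^av_j$ in $G(W)^\vee$ is a combination of the images of the $v_l$. Hence
\[
\phi_i(v_j)^q=\sum_lb_{jl}(u_i)\,\phi_{i+1}(v_l)
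\]
with fixed $b_{jl}\in\sO(X)\otimes_kA'$. At any place, the maximum $\rho$ of the $|\phi_i(v_j)|$ therefore satisfies $\rho^q\le C\rho$, with $C$ independent of the cycle. By Lemma~\ref{lem:places}, the $\phi_i$ lie in a fixed finite dimensional space $\Phi\subset\Gamma(\sF)$. After enlarging $\Phi$, the same holds for the dual bases.

Thus, at a dense set of points of $\Spec A$, the frame $P$ has the form $\sum_{j=1}^r\phi'_j\otimes\phi''_j$ with $\phi'_j,\phi''_j\in\Phi$. This condition is constructible, so $P$ has such a form over $K$. Then $G(P)$ is free, a contradiction.
\end{proof}

\begin{rmk}
For a given smooth simply connected variety over $\bar\F_p$, Esnault's question therefore has a positive answer exactly when all its stratified bundles are tempered. We do not know whether Theorem~\ref{thm:second} holds over larger fields, because Section~\ref{sec:spe} uses (F). Nor do we prove the full analogue of Grothendieck's theorem, namely that $f^*$ is an equivalence whenever $f$ induces an isomorphism of \'etale fundamental groups.
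\end{rmk}

\begin{thebibliography}{BDLD79}
\bibitem[And00]{And00} G.~Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000), 291--303.
\bibitem[BDLD79]{BDLD79} J.~Becker, J.~Denef, L.~Lipshitz, L.~van den Dries, \emph{Ultraproducts and approximation in local rings I}, Invent. Math. \textbf{51} (1979), 189--203.
\bibitem[BGT15]{BGT15} J.~Bell, D.~Ghioca, T.~Tucker, \emph{The dynamical Mordell--Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. \textbf{53} (2015), 313--328.
\bibitem[Bli13]{Bli13} M.~Blickle, \emph{Test ideals via algebras of $p^{-e}$-linear maps}, J. Algebraic Geom. \textbf{22} (2013), 49--83.
\bibitem[Esn12]{Esn12} H.~Esnault, \emph{On flat bundles in characteristic $0$ and $p>0$}, Proceedings of the European Congress of Mathematics, Krak\'ow, 2012.
\bibitem[EM10]{EM10} H.~Esnault, V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. \textbf{181} (2010), 449--465.
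\bibitem[ES16]{ES16} H.~Esnault, V.~Srinivas, \emph{Simply connected varieties in characteristic $p>0$}, with an appendix by J.-B.~Bost, Compositio Math. \textbf{152} (2016), 255--287.
\bibitem[ES19]{ES19} H.~Esnault, V.~Srinivas, \emph{A relative version of Gieseker's problem on stratifications in characteristic $p>0$}, Int. Math. Res. Not. (2019), arXiv:1705.06249.
\bibitem[Fak03]{Fak03} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.
\bibitem[Gie75]{Gie75} D.~Gieseker, \emph{Flat vector bundles and the fundamental group in non-zero characteristics}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 1--31.
\bibitem[Gro70]{Gro70} A.~Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. \textbf{2} (1970), 375--396.
\bibitem[Hru04]{Hru04} E.~Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.
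\bibitem[Hun92]{Hun92} C.~Huneke, \emph{Uniform bounds in noetherian rings}, Invent. Math. \textbf{107} (1992), 203--223.
\bibitem[Kin11]{Kin11} L.~Kindler, \emph{The Picard group of simply connected regular varieties and stratified line bundles}, arXiv:1104.2263.
\bibitem[LS77]{LS77} H.~Lange, U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. \textbf{156} (1977), 73--83.
\bibitem[Lan25]{Lan25} A.~Langer, \emph{Relative Gieseker's problem on $F$-divided bundles}, arXiv:2510.10583.
\bibitem[LZ25]{LZ25} A.~Langer, L.~Zhang, \emph{$F$-divided bundles on normal $F$-finite schemes}, arXiv:2510.10582.
\bibitem[Mal40]{Mal40} A.~Mal\v cev, \emph{On isomorphic matrix representations of infinite groups}, Mat. Sbornik \textbf{8} (1940), 405--422.
\bibitem[PP75]{PP75} G.~Pfister, D.~Popescu, \emph{Die strenge Approximationseigenschaft lokaler Ringe}, Invent. Math. \textbf{30} (1975), 145--174.
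\bibitem[Sun19]{Sun19} X.~Sun, \emph{Stratified bundles and representation spaces}, Adv. Math. \textbf{345} (2019).
\bibitem[SZ25]{SZ25} X.~Sun, L.~Zhang, \emph{The \'etale fundamental group and $F$-divided sheaves in characteristic $p>0$}, arXiv:2509.24360.
\bibitem[Var18]{Var18} Y.~Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. \textbf{27} (2018), 1--20.
\end{thebibliography}

\end{document}
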